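# Ground states of the quantum Heisenberg ferromagnet in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Are mixtures of fully polarized states the only infinite-volume ground states of the isotropic quantum Heisenberg ferromagnet? Koma and Nachtergaele proved this in one dimension. We show, for every spin, that the answer is yes in two dimensions and no in three, where a pure ground state with a localized hedgehog exists. The proofs have parallels with the boundary-charge method of Cha, Naaijkens and Nachtergaele, in a gapless, non-commuting model.

## 1. Problem and results

Fix a spin $S\in\{\frac12,1,\frac32,\dots\}$ at each site of $\mathbb Z^d$, and put
$$s_x=S_x/S,\qquad h_{xy}=2-2\,s_x\cdot s_y\ge0 .$$
For finite $\Lambda$, let $H_\Lambda$ be the sum of $h_e$ over the nearest-neighbour bonds $e$ that meet $\Lambda$. A state $\omega$ of the quasi-local algebra is a *ground state* if $\omega(A^*[H_\Lambda,A])\ge0$ for every finite $\Lambda$ and every $A$ supported in $\Lambda$.

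For each unit vector $c$, the *fully polarized* product state with $\omega(s_x)=c$ is a ground state. The problem is whether mixtures of these states are the only ones.

**Previous results.** Gottstein and Werner [GW] recorded the problem as open in 1995, referring to Bratteli and Robinson [BR, end of §6.2]. Matsui [M] classified the ground states of the anisotropic spin-½ chain. Koma and Nachtergaele [KN] treated all spins and the isotropic chain, answering the question positively for $d=1$.

To my knowledge it has remained open for every $d\ge2$ and every $S$. The known interface ground states in higher dimensions require anisotropy [MN]. Hedgehogs, also called Bloch points, have been studied in the physics literature for classical lattices [KT] and numerically for quantum spins (see the review [R]).

Let $\Lambda_R=[-R,R]^d\cap\mathbb Z^d$ and $E(R)=\sum_{e\subset\Lambda_R}\omega(h_e)$. The following results are new and hold for every $S$.

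**Theorem A.** For $d=2$, every ground state is a mixture of fully polarized states.

**Theorem B.** For $d\ge2$, every ground state satisfies $E(R)\le CR^{d-2}$ for all $R\ge1$.

**Theorem C.** For $d=3$, there is a pure ground state with
$$\sum_{x\ne0}\frac{1}{|x|^2}\Big(1-\frac{x}{|x|}\cdot\omega(s_x)\Big)<\infty .$$
It is not invariant under any nonzero translation. Its energy in the Euclidean ball of radius $R$ is $8\pi R+O(\sqrt R)$.

Theorem B is therefore sharp for $d=3$. We do not list all ground states for $d=3$, and we do not decide the question for $d\ge4$.

**Method.** For abelian quantum double models, Cha, Naaijkens and Nachtergaele [CNN] show that the charge in a box is a boundary observable, and that local operations remove all energy not forced by its value. Conditioning on the charge at a distant boundary then produces the charged ground states.

Our proofs also rest on local energy minimization, and have parallels with both halves of this idea. For Theorems A and B, we measure the magnetization along the boundary and rebuild the interior from the outcome. For Theorem C, the charge is the *position* of the hedgehog. An approximate Gauss law lets us read it from a distant shell, and conditioning on that reading localizes the hedgehog at vanishing energy cost.

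**Results used.** Besides standard analysis, we use the following.

1. [BKR] A ground state minimizes the expectation of $H_\Lambda$ among all states that agree with it outside $\Lambda$.
2. [St] A permutation-invariant state of an infinite tensor product is a mixture of product states with identical factors.
3. [SU, BCL] Let $f\in H^1_{\rm loc}(\mathbb R^3;\mathbb S^2)$ minimize the Dirichlet energy on every ball. Then $R^{-1}\int_{B_R(a)}|\nabla f|^2$ is nondecreasing in $R$, and is constant only if $f$ is $0$-homogeneous about $a$. If $f$ is not smooth near $a$, its limit as $R\to0$ is $8\pi$.

Constants $C$ depend only on $d$ and $S$. Subscripts indicate further dependence.

## 2. Reduction to qubits

Realize spin $S$ as the symmetric subspace of $2S$ qubits, and keep one qubit per site. A state $\omega$ then induces a qubit state $\omega^\flat$. A product of Pauli matrices $\sigma_x^\alpha$ at distinct sites has the same expectation as the corresponding product of the $s_x^\alpha$. Write $\|A\|_\flat=\omega^\flat(A^*A)^{1/2}$.

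For qubits, $h_{xy}=8\Pi$, where $\Pi$ is the singlet projection, and the swap is $U_{xy}=1-2\Pi$. Put $p(x,y)=\omega(h_{xy})$ for $x\neq y$, and $p(x,x)=0$. For unitaries $U,U'$,
$$\|1-U_{xy}\|_\flat^2=\tfrac12p(x,y),\qquad \|1-UU'\|_\flat\le\|1-U\|_\flat+\|1-U'\|_\flat .\tag{1}$$
We need the following standard path bound.

**Lemma 1.** Let $\mathcal P$ be a finite set of pairs with $|x-y|_\infty\le w$. Join each pair by the shortest path that changes the coordinates in order. Then
$$\sum_{\mathcal P}p(x,y)\le Cw^{d+2}\sum_ep(e),$$
where $e$ runs over the bonds used.

*Proof.* The swap $U_{xy}$ is a product of swaps along the path, each used at most twice. By (1) and Cauchy–Schwarz, $p(x,y)\le Cw\sum_{e\in\text{path}}p(e)$. Each bond lies on at most $Cw^{d+1}$ paths. ∎

## 3. Proof of Theorems A and B

Measure each spin with the six-outcome measurement $\{(1\pm s_x^\alpha)/6\}$, and record the vector $Z_x=\pm3\mathbf e_\alpha$. Then
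$$\mathbb E\,Z_x\cdot Z_y=1-\tfrac12p(x,y)+8\delta_{xy}.\tag{2}$$

**Lemma 2.** Let $\omega$ be a ground state and $\Lambda$ a finite set. Let $V_x\in\mathbb R^3$, $x\in\Lambda$, be functions of $(Z_z)_{z\in\Lambda}$. Then, with sums over nearest neighbours,
$$\omega(H_\Lambda)\le C\,\mathbb E\Big[\sum_{x,y\in\Lambda}|V_x-V_y|^2+\sum_{x\in\Lambda,\,y\notin\Lambda}\big(|V_x|^2-2V_x\cdot Z_y+1\big)\Big].$$

*Proof.* We use the projection trick of Hardt, Kinderlehrer and Lin [HKL]. Let $a$ be uniform in the ball of radius $\frac12$ in $\mathbb R^3$. Let $\pi_a(V)$ be the point where the ray from $a$ through $V$ meets $\mathbb S^2$. Then $\pi_a$ fixes $\mathbb S^2$, and $|\pi_aV-\pi_aV'|\le C|V-V'|/|V-a|$. Since $|a|^{-2}$ is locally integrable in $\mathbb R^3$,
$$\mathbb E_a|\pi_aV-\pi_aV'|^2\le C|V-V'|^2.\tag{3}$$

Measure the spins in $\Lambda$, then replace each by a spin fully polarized along $\pi_aV_x$. The averaged state agrees with $\omega$ outside $\Lambda$. Its interior bonds are bounded by (3).

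For a boundary bond, write the conditional expectation of $s_y$, given the outcomes in $\Lambda$, as the mean of a random unit vector $\nu$. The bond energy is $\mathbb E|\pi_aV_x-\nu|^2$. By (3) this is at most
$$C\,\mathbb E|V_x-\nu|^2=C\,\mathbb E(|V_x|^2-2V_x\cdot Z_y+1).$$
Now apply [BKR]. ∎

**Lemma 3.** Let $R_0,R,w,\ell$ be positive integers with $R_0+w<R$ and $\ell\le R$. Let $\chi:\mathbb Z^d\to[0,1]$ vanish on $\Lambda_{R_0+w}$ and equal $1$ for $|x|_\infty\ge R$. Every ground state satisfies
$$E(R)\le C\Big[\Big(1+\frac{w^2}{\ell}\Big)\big(E(R+\ell+w)-E(R_0)\big)+\sum_e|\nabla_e\chi|^2+\frac{|\Lambda_{R+\ell}\setminus\Lambda_{R_0}|}{w^{d+2}}+\frac{R^{d-1}}{w^d}\Big].$$

*Proof.* Take $R\le n<R+\ell$. For $x\in\Lambda_n$, let $k_x(z)$ be the probability distribution on $\Lambda_n$ proportional to $(w-|x-z|_\infty)_+$. Then $k_x\le Cw^{-d}$, and $|k_x-k_y|\le Cw^{-d-1}$ for neighbours $x,y$.

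Apply Lemma 2 to $\Lambda_n$ with $V_x=\chi_x\bar Z_x$, where $\bar Z_x=\sum_zk_x(z)Z_z$. On an interior bond,
$$|V_x-V_y|^2\le2\chi_x^2|\bar Z_x-\bar Z_y|^2+18|\chi_x-\chi_y|^2.$$
Since $k_x-k_y$ sums to zero, (2) and Lemma 1 give
$$\mathbb E|\bar Z_x-\bar Z_y|^2\le Cw^{-d}\sum_{e\subset x+\Lambda_w}p(e)+Cw^{-d-2}.$$
By (2), a boundary bond contributes at most $Cw^{-d}\big(1+\sum_{z\in y+\Lambda_w}p(y,z)\big)$.

Sum these bounds and average over the $\ell$ values of $n$. Each outer site $y$ occurs for only one $n$, so Lemma 1 produces the factor $w^2/\ell$. All bonds used lie in $\Lambda_{R+\ell+w}\setminus\Lambda_{R_0}$. ∎

**Proof of Theorem B.** Given $1\le\ell\le R_0$, take $w=\lceil\sqrt\ell\,\rceil$ and $R=R_0+2\ell$. Let $\chi$ be linear in $|x|_\infty$ between $R_0+\ell$ and $R$. Since $d\ge2$, Lemma 3 gives
$$E(R_0)\le C\big(E(R_0+4\ell)-E(R_0)\big)+CR_0^{d-1}/\ell .$$
Add $CE(R_0)$ to both sides (Widman's hole filling). For some $\vartheta<1$,
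$$E(R_0)\le\vartheta E(R_0+4\ell)+CR_0^{d-1}/\ell .$$
Fix $\gamma\in(\vartheta,1)$ and iterate with $\ell_j=\lceil\gamma^jR_0\rceil$ and $R_{j+1}=R_j+4\ell_j$. Then $R_j\le C(R_0+j)$, so $\vartheta^jE(R_j)\to0$. Hence
$$E(R_0)\le \frac{C}{R_0}\sum_{j\ge0}(\vartheta/\gamma)^j(R_0+j)^{d-1}\le CR_0^{d-2}.\qquad∎$$

**Proof of Theorem A.** Theorem B gives $E(\infty)<\infty$. Fix $K$. In Lemma 3 take $\ell=R$, $R_0=w=\lceil K\sqrt R\,\rceil$, and
$$\chi_x=\min\Big\{1,\frac{\log_+(|x|_\infty/2w)}{\log(R/2w)}\Big\}.$$
As $R\to\infty$, the first two terms vanish. Thus $E(\infty)\le C(K^{-4}+K^{-2})$ for every $K$, and $\omega(h_e)=0$ for every bond.

The kernel of $h_e$ consists of symmetric vectors, so $\omega$ is permutation invariant. By [St], $\omega=\int\rho^{\otimes\mathbb Z^2}d\mu(\rho)$. Zero energy forces $|\rho(s)|=1$ almost surely, so $\rho$ is fully polarized. ∎

## 4. Energy relative to a hedgehog

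From now on $d=3$. Put $u_x=u(x)=x/|x|$, $u_0=\mathbf e_3$, and $r_x=\max(1,|x|)$. For a bond $e=(x,y)$ with $y=x+\mathbf e_i$, put $r_e=r_x$ and $\nabla_ef=f_y-f_x$. Let $\mathcal R_e$ be a rotation of least angle taking $u_y$ to $u_x$.

Let $\xi_x=s_x-u_x$. For a state $\omega$, define
$$m_x=\omega(s_x),\qquad v_x=m_x-u_x,\qquad n_x=-2u_x\cdot v_x=|v_x|^2+1-|m_x|^2 .$$
On bonds put $n_e=n_x+n_y$ and
$$t_e=\omega(2-2s_x\cdot\mathcal R_es_y),\qquad D_e=t_e+n_e/r_e^2,$$
$$q_e=\omega(h_e)-|\nabla_eu|^2-2\nabla_eu\cdot\nabla_ev .$$
We use the sums
$$D=\sum_eD_e,\qquad P=\sum_x\frac{1-|m_x|^2}{r_x^2},\qquad N_a=\sum_x\frac{2-2u_{x-a}\cdot m_x}{r_{x-a}^2}\quad(a\in\mathbb Z^3).$$
Here $P$ measures the lack of polarization, and $N_a$ measures the distance from a hedgehog centred at $a$. Write $N=N_0$ and $N_*=\min_aN_a$, so that $N_*\le N\le D$. Let $\mathcal S$ be the set of states with $D<\infty$.

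We have
$$N_b\le C(N_a+|a-b|),\qquad |a|\le C(N+N_a+1).\tag{4}$$
To see this, write $m_x$ as the mean of a random unit vector $\nu$. Then $2-2c\cdot m_x=\mathbb E|c-\nu|^2$ for unit $c$, so the triangle inequality applies. For the first bound, sites with $|x-b|<2|a-b|$ contribute $O(|a-b|)$. Elsewhere $r_{x-a}\asymp r_{x-b}$ and $|u_{x-a}-u_{x-b}|\le C|a-b|/r_{x-b}$. For the second bound, sum $|u_x-u_{x-a}|^2$ over $|x|\le|a|/2$. In particular, the minimum $N_*$ is attained on $\mathcal S$.

**Local frames.** Call a lattice cube $B$ of side $w$ *regular* if its distance from $0$ is at least $10w$. On it, choose rotations $O_x$ with $O_xu_x=\mathbf e_3$ and $|\nabla_eO|\le C/r_e$. Define $p'$ like $p$, using the spins $s'_x=O_xs_x$. With $D_B=\sum_{e\subset B}D_e$,
$$p'(e)\le CD_e,\qquad\sum_{x,z\in B}p'(x,z)\le Cw^5D_B.\tag{5}$$
Indeed, $O_x^{-1}O_y$ differs from $\mathcal R_e$ by a rotation about $u_y$ through an angle $\varphi=O(1/r_e)$. On qubit $y$ this rotation is implemented by $W=\operatorname{diag}(1,e^{i\varphi})$. If $\Pi$ is the singlet projection associated with $t_e$, then
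$$\|W^*\Pi W\|_\flat\le\|\Pi\|_\flat+\|W-1\|_\flat\le\sqrt{t_e}+|\varphi|\sqrt{n_y}.$$
This proves the first bound in (5), and Lemma 1 gives the second.

**Lemma 4.** For $\omega\in\mathcal S$ there are numbers $\eta_e\ge0$, continuous in $\omega$, such that:

(a) $\sum_e\eta_e/r_e^2\le C(1+\sqrt D)$.

(b) $|\nabla_ev|^2\le CD_e$.

(c) $|q_e-t_e|+r_e^{-1}|\omega(\xi_x\times\xi_y)|\le C\big(r_e^{-1}\sqrt{t_en_e}+r_e^{-2}(n_e+\eta_e)\big)$.

(d) $2g\cdot\nabla_ev-|g|^2\le q_e+C(|g|^2+r_e^{-2})\eta_e$ for all $g\in\mathbb R^3$.

*Proof.* Cover all but finitely many bonds by regular cubes with bounded overlap, of side $w\asymp r^{2/5}$ at distance $r$ from $0$. On the exceptional bonds put $\eta_e=1$. Assign every other bond $e=(x,y)$ to a cube $B$ containing it, and put
$$\eta_e=r_e^{-2}+w^{-3}+\sqrt{p'(e)}+w^{-3}\sum_{z\in B}\sqrt{p'(x,z)} .$$

(a) By (5), the sum of $\eta_e$ over the bonds assigned to $B$ is at most $C(1+w^{5/2}\sqrt{D_B})$. Both $\sum_Br^{-2}$ and $\sum_Br^{-4}w^5$ are bounded by $C\sum_xr_x^{-16/5}<\infty$. Cauchy–Schwarz gives (a).

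We next prove
$$\omega\big((g\cdot s_x)(g\cdot s_y)\big)\ge-C\eta_e|g|^2,\qquad|\omega(\xi_x\otimes\xi_y)|\le C(n_e+\eta_e).\tag{6}$$
Both bounds are trivial on exceptional bonds. Otherwise let $G_{xy}=\omega(s'_x\otimes s'_y)$, a real $3\times3$ matrix. For $z\ne z'$ in $B$, a bounded product of the transpositions $(xy),(xz),(xz')$ takes $(x,y)$ to $(z,z')$. Using (1) and averaging over $z,z'$ gives
$$|G_{xy}-G|\le C\eta_e,\qquad G=w^{-6}\sum_{z,z'\in B}\operatorname{Re}\omega(s'_z\otimes s'_{z'}).$$
The matrix $G$ is bounded, symmetric and positive semidefinite. Hence $a\cdot Gb\ge-\frac14(a-b)\cdot G(a-b)$. Taking $a=O_xg$ and $b=O_yg$ gives the first bound in (6).

For the second, note that $\operatorname{tr}G_{xy}\le1$ and $G_{xy}^{33}\ge1-n_e/2$. Positivity of $G$ then makes the upper $2\times2$ block of $G_{xy}$ of size $O(n_e+\eta_e)$. The other entries of $\omega(O_x\xi_x\otimes O_y\xi_y)$ are $O(n_e)$, because each contains a nonpositive factor $s'^{3}-1$ that commutes with the other factor.

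(b) Use the qubit frame $(\sigma_x,\mathcal R_e\sigma_y)$, in which $t_e=8\omega^\flat(\Pi)$. A self-adjoint $Y$ that is odd under the swap satisfies $Y=\Pi Y+Y\Pi$. Therefore
$$|\omega^\flat(Y)|\le\sqrt{t_e}\,\|Y\|_\flat.\tag{7}$$
This gives $|v_x-\mathcal R_ev_y|\le C\sqrt{t_e}$. Since $|\mathcal R_e-1|\le C/r_e$ and $|v_y|^2\le n_y$, (b) follows.

(c) In the same frame, let $Y$ be a component of the qubit version of $\xi_x\times\mathcal R_e\xi_y$, and let $\uparrow$ denote the direction $u_x$. The vector $Y|{\uparrow\uparrow}\rangle$ is antisymmetric and proportional to $|{\downarrow\downarrow}\rangle$, so it vanishes. Thus $\|Y\|_\flat\le C\sqrt{n_e}$, and (7) gives
$$|\omega(\xi_x\times\mathcal R_e\xi_y)|\le C\sqrt{t_en_e}.$$
Expanding the definitions gives
$$q_e-t_e=2\omega\big(\xi_x\cdot(1-\mathcal R_e^{-1})\mathcal R_e\xi_y\big).$$
The matrix $1-\mathcal R_e^{-1}$ is $O(r_e^{-1})$, and its symmetric part is $O(r_e^{-2})$. Together with (6), this proves (c).

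(d) In the unrotated qubit frame, put $k=g+\nabla_eu$ and $Y=k\cdot(\sigma_y-\sigma_x)$. Then
$$0\le\tfrac12(4\Pi-Y)^2=h_e-2Y+|k|^2-(k\cdot\sigma_x)(k\cdot\sigma_y).$$
Take expectations and use (6). ∎

The lattice Laplacian satisfies $\Delta_{\rm lat}u_x=-2u_x/r_x^2+O(r_x^{-4})$. Define the *renormalized energy* on $\mathcal S$ by
$$F=\sum_eq_e-2\sum_x\Delta_{\rm lat}u_x\cdot v_x=\sum_eq_e-2N+O(1).\tag{8}$$
Lemma 4 gives $\sum_e|q_e-t_e|\le C(\sqrt{DN}+N+1+\sqrt D)$. Consequently
$$\sum_e|q_e|+|F|\le C(D+1),\qquad D\le2F+C(N+1).\tag{9}$$

**Lemma 5.** The set $\mathcal S$ and the functional $F$ are invariant under lattice translations. If $\tilde\omega$ agrees with $\omega\in\mathcal S$ outside a finite set $\Lambda$, then $F(\tilde\omega)-F(\omega)=(\tilde\omega-\omega)(H_\Lambda)$.

*Proof.* By the argument for (5), $\sqrt{t_e}$ is Lipschitz in the rotation $\mathcal R_e$. For fixed $a$ we have $|\mathcal R_{e+a}-\mathcal R_e|=O(r_e^{-2})$. With (4), this shows that $\mathcal S$ is invariant.

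Fix a smooth radial function $\psi$ that equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. Put $\psi_L=\psi(\cdot/L)$, and let $\psi_L(e)$ be its average over the endpoints of $e$. Then
$$F=\lim_{L\to\infty}\sum_e\psi_L(e)\big(\omega(h_e)-|\nabla_eu|^2\big).\tag{10}$$
This is summation by parts. The cutoff term vanishes in the limit because $\nabla\psi_L\cdot\nabla u=0$, so $\sum_{y\sim x}(\psi_L(y)-\psi_L(x))(u_y-u_x)=O(L^{-4})$ on $O(L^3)$ sites. Formula (10) proves the last assertion.

A translation changes the sum in (10) by $\sum_e(\psi_L(e-a)-\psi_L(e))\,\omega(h_e)$. By Lemma 4(b) and (9), replacing $\omega(h_e)$ here by $|\nabla_eu|^2$ costs $O(L^{-1/2})$. After that replacement, the symmetry $x\mapsto-x$ turns the first difference of $\psi_L$ into a second difference. The remaining sum is $O(L^{-1})$. ∎

For a finitely supported vector field $f$, define the spin current
$$J(f)=\sum_e\nabla_ef\cdot\omega(s_x\times s_y).$$
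Now let $f$ be scalar, let $A=\sum_xf_xS^\alpha_x$, and put $\omega^\tau=\omega(e^{i\tau A}\cdot e^{-i\tau A})$. All spins rotate about the same axis, so the rotated bond energy depends only on $\tau\nabla_ef$. Hence
$$F(\omega^\tau)=F(\omega)+2\tau J(f\mathbf e_\alpha)+O\Big(\tau^2\sum_e|\nabla_ef|^2\Big).\tag{11}$$

## 5. Polarized states of low energy are near a hedgehog

Write $\|f\|_*^2=\int_{\mathbb R^3}|f|^2|x|^{-2}dx$. On $\dot H^1(\mathbb R^3;\mathbb R^3)$ define $Q(\zeta)=\|\nabla\zeta\|_2^2-2\|\zeta\|_*^2$.

**Lemma 6.** Let $\zeta_j$ be bounded in $\dot H^1\cap L^\infty$. Suppose that $\|1-|u+\zeta_j|\|_*\to0$ and $\limsup Q(\zeta_j)\le0$. Then, along a subsequence, $Q(\zeta_j)\to0$ and $\|u+\zeta_j-u(\cdot-a)\|_*\to0$ for some $a\in\mathbb R^3$.

*Proof.* Pass to a weak limit $\zeta$. On balls the convergence is strong in $\|\cdot\|_*$, so $f=u+\zeta$ has unit length.

*Positivity.* Following Lin [L], put $\mathcal L(A)=|A|^2+\operatorname{tr}A^2-(\operatorname{tr}A)^2$. If $A$ has eigenvalues $\lambda_1,\lambda_2,0$, then $\mathcal L(A)=|A|^2-2\lambda_1\lambda_2\ge0$. This applies to $\nabla f$. Using $\nabla u=(1-u\otimes u)/|x|$ and $2u\cdot\zeta=-|\zeta|^2$, we find
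$$\mathcal L(\nabla f)=\mathcal L(\nabla\zeta)+2|x|^{-1}\partial_r|\zeta|^2.$$
The expression $\operatorname{tr}A^2-(\operatorname{tr}A)^2$ is a null Lagrangian, so integration gives
$$Q(\zeta)=\int\mathcal L(\nabla f)\ge0.\tag{12}$$
This holds whenever $\zeta\in\dot H^1$ and $|u+\zeta|=1$.

*Tails.* For a vector field $z$ on $\mathbb S^2$, with normalized $L^2$ norms,
$$\|\nabla z\|^2-2\|z\|^2\ge-C\|z\|\,\|u\cdot z\|.\tag{13}$$
Indeed, let $b$ and $z_2$ be the spherical-harmonic components of $z$ of degrees $0$ and $2$. The left side is at least $4\|z_2\|^2-2|b|^2$. The field $(b\cdot u)u$ equals $b/3$ plus a degree-two harmonic of norm $\sqrt2|b|/3$. Pairing it with $z$ gives $|b|\le\sqrt2\|z_2\|+\sqrt3\|u\cdot z\|$, which proves (13).

We have $2u\cdot\zeta_j=|u+\zeta_j|^2-1-|\zeta_j|^2$, and $\zeta_j$ is bounded in $L^6$. Thus $\|1_{|x|>K}\,u\cdot\zeta_j\|_*\le CK^{-1/2}+o(1)$. Outside $B_K$, apply (13) and the radial Hardy inequality. Inside, use weak lower semicontinuity. This gives
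$$Q(\zeta_j)\ge\int_{B_K}\Big(|\nabla\zeta|^2-\frac{2|\zeta|^2}{|x|^2}\Big)+\tfrac14\|1_{|x|>K}\zeta_j\|_*^2-CK^{-1/2}-o(1).$$
Let $j\to\infty$ and then $K\to\infty$. By (12), $Q(\zeta_j)\to Q(\zeta)=0$ and $\|\zeta_j-\zeta\|_*\to0$.

*Identification* (compare [AL]). Apply (12) to compactly supported modifications of $f$. Since $Q(\zeta)=0$, the map $f$ minimizes the Dirichlet energy on every ball.

Along some sequence $R\to\infty$, we have $\zeta(R\,\cdot)\to0$ in $H^1(\mathbb S^2)$. If $f$ were smooth, it would therefore have degree one on some large sphere, which is impossible. So $f$ has a singular point $a$.

Now $R^{-1}\int_{B_R(a)}|\nabla f|^2$ tends to $8\pi$ both as $R\to0$ and as $R\to\infty$. Hence $f$ is $0$-homogeneous about $a$. Since $f-u(\cdot-a)\in L^6$, this difference vanishes. ∎

**Proposition 7.** For every $\varepsilon>0$, the positive and negative parts of $F$ satisfy, on $\mathcal S$,
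$$F_-\le\varepsilon D+C_\varepsilon(P+1),\qquad N_*\le\varepsilon D+C_\varepsilon(F_++P+1).$$

*Proof.* Suppose either bound fails. By (9) and $N_*\le D$, there is then a sequence of violating states with $D\to\infty$, $P=o(D)$ and $F_+=o(D)$. We show that $F=o(D)$ and $N_*=o(D)$ along a subsequence, a contradiction.

Let $\tilde v$ be the trilinear interpolation of $v$. Put $\delta=D^{-1/8}$, let $z$ be uniform in the unit ball, and define
$$\zeta(x)=\mathbb E_z\,\tilde v(x+\delta|x|z),\qquad g_i(x)=\mathbb E_z\,(\partial_i\tilde v)(x+\delta|x|z).$$
The maps $x\mapsto x+\delta|x|z$ are bi-Lipschitz with Jacobian $1+O(\delta)$. By Lemma 4(b),
$$\|\partial_i\zeta-g_i\|_2+\|\zeta-\tilde v\|_*\le C\delta\sqrt D .$$
Since $|\tilde v|\le2$, the divergence theorem gives $|g_i(x)|\le C/(\delta r_x)$.

We can write $g_i(x)=\sum_e\mu_x(e)\nabla_ev$. Here $\mu_x$ is a probability distribution on bonds parallel to $\mathbf e_i$ with $r_e\asymp r_x$, and $\int\mu_x(e)\,dx\le1+C\delta$. Lemma 4(d) with $g=g_i(x)$ yields
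$$|g_i(x)|^2\le\sum_e\mu_x(e)\big(q_e+C\delta^{-2}\eta_e/r_e^2\big).$$
Each bracket is nonnegative, by the same inequality with $g=0$. Integrating and using Lemma 4(a), we get
$$\|\nabla\zeta\|_2^2\le\sum_eq_e+o(D).$$

Extend lattice functions to be constant on unit cells. Then
$$\|\tilde v-v\|_*^2\le C\sum_e|\nabla_ev|/r_e^2\le C\sqrt D.$$
The integral of $|x|^{-2}$ over a cell is $r_x^{-2}+O(r_x^{-4})$, and discretizing $u$ changes it by $O(1)$ in $\|\cdot\|_*$. Since $P=o(D)$, it follows that
$$N=\|\zeta\|_*^2+o(D),\qquad\|1-|u+\zeta|\|_*^2=o(D).$$
By (8), $Q(\zeta)\le F+o(D)$.

Apply Lemma 6 to $\zeta(D\,\cdot)$. This rescaling divides each of the quadratic integrals by $D$. We obtain $F=o(D)$, and lattice points $b=O(D)$ with
$$\sum_x(2-2u_{x-b}\cdot m_x)/r_x^2=o(D).$$
For any $\beta>0$, sites with $|x-b|\le\beta D$ contribute $O(\beta D)$ to $N_b$. Elsewhere $r_x\le C_\beta r_{x-b}$. Hence $N_b=o(D)$. ∎

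## 6. A Gauss law for the position

Fix a smooth $\phi\ge0$ that equals $1$ on $\{\frac12\le|x|\le8\}$ and is supported in $\{\frac14\le|x|\le16\}$. For dyadic $r\ge4$, define $X_r,J_r\in\mathbb R^3$ and $M_r\ge0$ by
$$X_r=\frac3{8\pi}\sum_x\Delta\psi_r(x)\,v_x,\qquad M_r=r^{-2}\sum_x\phi(x/r)\,n_x,$$
$$b\cdot J_r=\frac3{8\pi}J\big((\psi_{2r}-\psi_r)\,b\times u\big)\qquad(b\in\mathbb R^3).$$
The quantity $X_r$ is our boundary charge. It involves only the shell $r\le|x|\le2r$, and it estimates the position of the hedgehog.

**Lemma 8.** Let $\omega\in\mathcal S$. Sums over scales are dyadic.

(a) If $a\in\mathbb Z^3$ and $|a|\le r/8$, then
$$|X_r-a|\le C\big(\sqrt{rN_a}+|a|^2/r\big),\qquad\sum_{r'\ge r}M_{r'}\le C\big(N_a+|a|^2/r\big).$$

(b) For $0<\theta<1$ there are $\mathcal E_r\ge0$ with
$$|X_{2r}-X_r-J_r|\le C\theta^{-1}M_r+\mathcal E_r,\qquad\sum_r\mathcal E_r\le C\theta D+C_\theta .$$

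*Proof.* (a) By Cauchy–Schwarz, replacing $m_x$ by $u_{x-a}$ changes $X_r$ by at most $C\sqrt{rN_a}$. On the shell,
$$u_{x-a}-u_x=-\frac{a-(a\cdot u_x)u_x}{|x|}+O(|a|^2/r^2).$$
The main term has spherical average $-2a/(3|x|)$, and $\int\Delta\psi_r/|x|=-4\pi$. The Riemann-sum error is $O(|a|/r)$. This proves the first bound. The second follows from $n_x\le2(2-2u_{x-a}\cdot m_x)+C|a|^2/r_x^2$.

(b) Let $|b|=1$, $\chi=\psi_{2r}-\psi_r$ and $f=\chi\,b\times u$. Substituting $s=u+\xi$ gives
$$J(f)=-\sum_xf_x\cdot(u_x\times\Delta_{\rm lat}u_x)+\sum_xv_x\cdot\sum_{y\sim x}u_y\times(f_y-f_x)+\sum_e\nabla_ef\cdot\omega(\xi_x\times\xi_y).$$
The first term is $O(1/r)$. Up to $O(r^{-4})$, the inner sum in the second term is
$$u\times\Delta f+2\sum_i\partial_iu\times\partial_if=\Delta\chi\,\big(b-(b\cdot u)u\big)+\frac{4\chi}{|x|^2}(b\cdot u)u .$$
Since $u_x\cdot v_x=-n_x/2$, the second term equals
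$$\frac{8\pi}3\,b\cdot(X_{2r}-X_r)+O(M_r+1/r).$$
Bound the third term by Lemma 4(c), using $r^{-1}\sqrt{t_en_e}\le\theta t_e+\theta^{-1}n_e/r^2$. The claim follows with
$$\mathcal E_r=C\Big(r^{-1}+\sum_e(\theta t_e+\eta_e/r_e^2)\Big),$$
where $e$ runs over the bonds in $\{r/2\le|x|\le8r\}$. Lemma 4(a) bounds the sum over $r$. ∎

## 7. Measuring at low energy cost

We use von Neumann's Gaussian measurement of an observable $A$. It has outcome $q\in\mathbb R$ and Kraus operators
$$K_q=(2\pi)^{-1/4}e^{-(A-q)^2/4}.$$
In an eigenbasis of $A$ one checks two facts:

- Averaged over $q$, the state after the measurement is $\mathbb E\,\omega^\tau$, with $\tau$ a centred Gaussian of variance $\frac14$.
- Averaged over $q$, the expectation of $(A-q)^2$ after the measurement is $1$.

For local $A$, the conditioned states stay in $\mathcal S$. Indeed, outside the support of $A$ each is dominated by a multiple of the original state.

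Call $A=\sum_xf_xS_x^\alpha$ *elementary at scale $r$* if $f$ is supported in $\{r/4\le|x|\le16r\}$ and
$$|f|\le C_\kappa r^{-3/2},\qquad|\nabla f|\le C_\kappa r^{-5/2}.$$
Here $\kappa>0$ is a small parameter. Fix a large dyadic $r_0=r_0(\kappa)$.

For each dyadic $r\ge r_0$, choose regular cubes $B$ of side $w\asymp\kappa r$ inside $\{r/2\le|x|\le4r\}$. We require that their overlap is bounded by an absolute constant and that their concentric half-size cubes cover $\{r\le|x|\le2r\}$. On each $B$ choose probability weights $k_x$, extended by zero, with $k_x\le Cw^{-3}$ and $|\nabla k|\le Cw^{-4}$, and with $k_x\ge w^{-3}/C$ on the half-size cube. Put $\bar s_B=\sum_xk_xO_xs_x$.

Consider the components of $r^{3/2}\bar s_B$, and the observables whose expectations are $r^{1/2}X_r$ and $r^{1/2}M_r$. Each is a constant plus at most three elementary observables. This gives at most $C_\kappa$ elementary observables per scale.

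Given $\omega\in\mathcal S$, take any dyadic $L\ge r_0$ with $\sum_{|x|\ge L}n_x/r_x^2\le1$. Measure these elementary observables one after another, from scale $L$ down to scale $r_0$. For dyadic $r$, let $\omega_r$ be the random state after all measurements at scales $\ge r/64$. Let $\mathbb E_r$ be conditional expectation given those outcomes, and let $\omega'=\omega_1$ be the final state.

**Lemma 9.** For dyadic $r\le L/2$, the following hold.

(a) For every $b\in\mathbb Z^3$,
$$\mathbb EF(\omega_r)\le F(\omega)+C_\kappa r^{-2},\qquad\mathbb EN(\omega_r)\le N(\omega)+C_\kappa r^{-2},$$
$$\mathbb ED(\omega_r)\le CD(\omega)+C_\kappa,\qquad N_b(\omega_r)\le\mathbb E_rN_b(\omega')+C_\kappa .$$

(b) If $r\ge r_0$ and $Y\in\{X_r,X_{2r},M_r,J_r\}$, then $\mathbb E_rY(\omega')=Y(\omega_r)$. For the first three choices of $Y$,
$$\mathbb E|Y(\omega')-Y(\omega_r)|\le C_\kappa r^{-1/2}.$$

(c) $\displaystyle\mathbb E\sum_{|x|\ge r}\frac{1-|\omega_r(s_x)|^2}{r_x^2}\le C\kappa^2D(\omega)+C_\kappa$.

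*Proof.* (a) Terms linear in $\tau$ average to zero. By (11), one measurement at scale $r$ changes the mean of $F$ by at most $C_\kappa r^{-2}$. It changes the mean of $m_x$ by $O(f_x^2)$, and hence that of $N_b$ by at most $C_\kappa r^{-2}$, uniformly in $b$. Sum over scales, and use (9) for $D$.

(b) Measurements made after $\omega_r$ are supported in $\{|x|\le r/8\}$. This proves the identity.

Suppose $A$ was measured with outcome $q$, and consider the root mean square of $A-q$ in the current state. It starts at $1$. We have
$$\|e^{i\tau A'}Ae^{-i\tau A'}-A\|\le|\tau|\,\|[A,A']\|.$$
So a later measurement of $A'$ increases it by at most $\|[A,A']\|\le C\sum_x|f_xf'_x|\le C_\kappa$. At most $C_\kappa$ measured observables overlap $A$. Hence every later state $\tilde\omega$ in the sequence satisfies
$$\mathbb E\,\tilde\omega\big((A-q)^2\big)\le C_\kappa.\tag{14}$$
Applying (14) to both $\omega_r$ and $\omega'$ proves (b).

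(c) In any state, convexity and (5) give
$$\sum_xk_x(1-|m_x|^2)\le1-|\omega(\bar s_B)|^2\le\tfrac12\sum_{x,z}k_xk_zp'(x,z)+\operatorname{Var}\bar s_B\le \frac{CD_B}{w}+\operatorname{Var}\bar s_B .$$
For a cube at scale $r'\ge r$, the expected variance in $\omega_r$ is at most $C_\kappa r'^{-3}$, by (14). Multiply by $w^3/r'^2$, sum over cubes and scales, and use (a).

Sites with $|x|<r_0$ contribute at most $C_\kappa$. So do sites with $|x|>L$, by $1-|m_x|^2\le n_x$, the choice of $L$, and the proof of (a). ∎

**Corollary 10.** Let $\varepsilon>0$. On $\mathcal S$ we have $F\ge-\varepsilon D-C_\varepsilon$. If $F(\omega)\le1$ and $\kappa$ is small enough in terms of $\varepsilon$, then
$$\mathbb EN_*(\omega')\le\varepsilon D(\omega)+C_{\varepsilon,\kappa}.$$

*Proof.* Proposition 7 and Lemma 9 give, for any $\varepsilon_1>0$,
$$\mathbb EF_-(\omega')\le C(\varepsilon_1+C_{\varepsilon_1}\kappa^2)D(\omega)+C_{\varepsilon_1,\kappa}.$$
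The coefficient of $D(\omega)$ can be made arbitrarily small by choosing $\varepsilon_1$ and then $\kappa$. The first claim follows from $F(\omega)\ge\mathbb EF(\omega')-C_\kappa$.

If $F(\omega)\le1$, then $\mathbb EF_+(\omega')\le\mathbb EF_-(\omega')+C_\kappa$. Apply the second inequality of Proposition 7 with a small multiple of $\varepsilon$. Then choose $\varepsilon_1$, and finally $\kappa$. ∎

## 8. Proof of Theorem C

Let $R$ be large and dyadic, and put $\lambda=R^{-2}$. Consider the weakly pinned energy
$$F_\lambda=F+\lambda N,\qquad I_\lambda=\inf_{\mathcal S}F_\lambda .$$
Corollary 10 and (9) show that $I_\lambda>-\infty$. The product state polarized along $u$ shows that $I_\lambda\le0$.

Choose $\omega\in\mathcal S$ with $F_\lambda(\omega)\le I_\lambda+\lambda$, and put $\rho=N(\omega)$. Then $F(\omega)\le1$ and $D(\omega)\le C(\rho+1)$.

**We claim that $\rho$ is bounded uniformly in $R$.** Perform the measurements of §7 with $L\ge2R$. The parameters $\theta,\varepsilon,\kappa$ will be fixed in that order, independently of $R$. Constants $C'$ may depend on all three.

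**Step 1: the currents are small.** Let $r_0\le r\le R$ and $\delta_r=F_\lambda(\omega_r)-I_\lambda\ge0$. By Lemma 9(a), $\mathbb E\delta_r\le C'r^{-2}$.

Each component of $J_r$ is a sum of three terms $J(f\mathbf e_\alpha)$, where $f$ is supported in $\{r\le|x|\le4r\}$, $|f|\le C$, and $\sum_e|\nabla_ef|^2\le Cr$. Applying (11) to $\omega_r$ gives, for all $\tau$,
$$0\le\delta_r+2\tau J(f\mathbf e_\alpha)+C\tau^2r+C\lambda|\tau|r .$$
Take $\tau=\pm r^{-3/2}$. It follows that $\mathbb E|J_r(\omega_r)|\le C'r^{-1/2}$.

**Step 2: the charge is nearly the same at successive scales.** Apply Lemma 8(b) to $\omega'$ and take $\mathbb E_r$. By Lemma 9(b),
$$|X_{2r}(\omega_r)-X_r(\omega_r)|\le|J_r(\omega_r)|+C\theta^{-1}M_r(\omega_r)+\mathbb E_r\mathcal E_r(\omega').$$
Use Step 1, and use Lemma 9(b) again to return to $\omega'$. We obtain random variables $W_r\ge0$, for $r_0\le r<R$, such that
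$$|X_{2r}(\omega')-X_r(\omega')|\le C\theta^{-1}M_r(\omega')+W_r,\qquad\mathbb E\sum_rW_r\le C\theta\rho+C'.\tag{15}$$

**Step 3: the distant outcomes nearly determine the position.** Starting from $\omega_R$, run the remaining measurements twice, independently. Call the final states $\omega',\omega''$, and use primes for their associated quantities. Let $a',a''$ minimize $N_a$ in these states. Put
$$\ell=1+|a'|+|a''|,\qquad\Xi=\sum_{|x|\ge R}|m'_x-m''_x|^2/r_x^2 .$$
By (4) and Lemma 9(a), $\mathbb E\ell\le C\rho+C'$.

For $|x|\ge R$ we have $\mathbb E_Rm'_x=\omega_R(s_x)$, so $\mathbb E_R|m'_x-m''_x|^2\le2(1-|\omega_R(s_x)|^2)$. Lemma 9 therefore gives
$$\mathbb E\,\Xi\le C\kappa^2\rho+C',\qquad\mathbb E|X'_R-X''_R|\le C'.$$

Assume $\theta^2\le\frac18$. For each outcome, let $r$ be the least dyadic number that is at least $\max(r_0,\theta^{-2}\ell)$. Then $\ell^2/r\le\theta^2\ell$, and for every $T\ge0$,
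$$\sqrt{rT}\le2\theta\ell+r_0+\theta^{-3}T.$$
Lemma 8(a) bounds $|X'_r-a'|$ and $|X''_r-a''|$. To compare $X'_r$ with $X''_r$, distinguish two cases:

- If $r\ge R$, Cauchy–Schwarz gives $|X'_r-X''_r|\le C\sqrt{r\,\Xi}$.
- If $r<R$, sum (15) over the scales from $r$ to $R/2$ in each copy, and bound the sum of the $M$ terms by Lemma 8(a).

In both cases,
$$|a'-a''|\le C\theta\ell+C_\theta(N'_*+N''_*+\Xi)+\sum_{r'}(W'_{r'}+W''_{r'})+|X'_R-X''_R|+C'.$$
Take expectations, and use (4) and Corollary 10:
$$\mathbb EN_{a''}(\omega')\le C\,\mathbb E\big(N'_*+|a'-a''|\big)\le\big(C\theta+C_\theta(\varepsilon+\kappa^2)\big)\rho+C'.$$
Choose $\theta$, then $\varepsilon$, then $\kappa$, so that the coefficient of $\rho$ is at most $\frac12$.

Given the outcomes that define $\omega_R$, the point $a''$ is independent of $\omega'$. The last inequality of Lemma 9(a) thus gives
$$\mathbb EN_{a''}(\omega_R)\le\rho/2+C'.$$

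**Step 4: recentring.** Translate $\omega_R$ so that $a''$ moves to the origin. By Lemma 5, this leaves $F$ unchanged. Hence
$$F(\omega)+\lambda\rho-\lambda\le I_\lambda\le\mathbb E\big[F(\omega_R)+\lambda N_{a''}(\omega_R)\big]\le F(\omega)+C'R^{-2}+\lambda(\rho/2+C').$$
Since $\lambda=R^{-2}$, we get $\rho\le C'$. This proves the claim, and also gives $D(\omega)\le C'$.

**Step 5: removing the pinning.** Let $\bar\omega$ be a weak\* limit point of these states as $R\to\infty$. By Fatou's lemma, $D(\bar\omega)<\infty$.

Let $\Phi$ be a unital completely positive map acting in a finite set $\Lambda$. Near-minimality and Lemma 5 give $\omega(\Phi(H_\Lambda)-H_\Lambda)\ge-C_\Lambda\lambda$. In the limit,
$$\bar\omega(\Phi(H_\Lambda))\ge\bar\omega(H_\Lambda).$$
Let $A$ be supported in $\Lambda$. Differentiating along conjugation by $e^{itA^*A}$ gives $\bar\omega([H_\Lambda,A^*A])=0$. Differentiating along the semigroup generated by $B\mapsto A^*BA-\frac12\{A^*A,B\}$ then gives $\bar\omega(A^*[H_\Lambda,A])\ge0$. So $\bar\omega$ is a ground state.

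The ground states form a compact face of the state space [BR, Theorem 5.3.37]. The functional $D$ is affine and lower semicontinuous, so it attains its minimum on this face at an extreme point. That point is a pure ground state with $N\le D<\infty$.

If it were invariant under translation by $a\ne0$, then $N_{ka}=N$ for all $k$, contradicting (4). Finally, sum
$$\omega(h_e)=|\nabla_eu|^2+2\nabla_eu\cdot\nabla_ev+q_e$$
over the bonds in the ball of radius $R$. By Lemma 4(b) and (9), the three terms contribute $8\pi R+O(\log R)$, $O(\sqrt R)$ and $O(1)$. ∎
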